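\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand\Aff{\operatorname{Aff}}
\newcommand\diag{\operatorname{diag}}
\newcommand\rk{\operatorname{rk}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\eps{\varepsilon}
\newcommand\Ccal{\mathcal C}
\newcommand\Mcal{\mathcal M}
\newcommand\Ncal{\mathcal N}
\newcommand\Mt{\widetilde{\mathcal M}}
\newcommand\Mh{\widehat{\mathcal M}}
\newcommand\Ints{\mathbb Z}

\begin{document}

\title[Rigidity of subrings and flags]{Rigidity of finitely generated subrings and of intersections of flags in finite von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finite von Neumann algebra with separable predual is contained in a II$_1$-factor that has a weakly dense, finitely generated subring with the following property: each unital ring homomorphism from it into the operators affiliated with a finite von Neumann algebra is similar to the restriction of a normal $*$-homomorphism. It is likewise contained in a II$_1$-factor that is determined by the lattice equations satisfied by two flags and a projection. We deduce that there are an intersection property for flags, and a linear inequality for ranks of products, that hold in all Connes embeddable II$_1$-factors but not in all II$_1$-factors.
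\end{abstract}

\maketitle

\section{Introduction and summary of results}

A.\ Connes~\cite{Co76} asked whether every II$_1$-factor with separable predual embeds in an ultrapower $R^\omega$ of the hyperfinite II$_1$-factor. One way to look for a counterexample, taken up by Collins and Dykema~\cite{CD09}, is to test in arbitrary factors the facts about intersections of flags that lie behind Horn's inequalities. These tests did not separate the two classes of factors. Bercovici, Collins, Dykema, Li and Timotin~\cite{BCDLT10} used lattice polynomials to show that every Horn triple with Littlewood--Richardson coefficient $1$ has the intersection property in every II$_1$-factor. Bercovici, Collins, Dykema and Li~\cite{BCDL} deduced that the possible singular numbers of a product $AB$ are the same in all finite von Neumann algebras as in $R^\omega$.

Connes' question has since been answered in the negative~\cite{JNVWY}. The obstruction found there involves adjoints and traces of products. This leaves the question of whether intersections and their dimensions, which do not see orthogonality, can distinguish a factor from the embeddable ones. We show that they can, and that they can in fact determine a factor completely.

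The main theorems are Theorems~\ref{thm:ring} and~\ref{thm:flags}. The first says that every finite von Neumann algebra with separable predual lies in a II$_1$-factor $\Mt$ having a weakly dense, finitely generated subring that is rigid in the following sense. Every unital homomorphism from this ring into the operators affiliated with a finite von Neumann algebra $\Ncal$ is similar to the restriction of an embedding of $\Mt$ in $\Ncal$. Nothing is assumed about adjoints, norms or traces. If the relations of the ring hold only up to errors of small rank, then $\Mt$ still embeds in an ultraproduct. The second theorem is the corresponding statement for a configuration consisting of two finite flags and one projection.

Applied to a non-embeddable algebra, these results give a lattice polynomial $w$ and a number $c>0$ such that $\tau(w(\Ccal))\ge c$ for every configuration $\Ccal$ in every embeddable II$_1$-factor, while $w(\Ccal)=0$ for some configuration in another II$_1$-factor (Corollary~\ref{cor:intersection}). They also give an inequality
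\[
\sum_{i,j}c_{ij}\rk(A_iA_j)\ge0
\]
that holds in $R^\omega$ and fails in some II$_1$-factor (Corollary~\ref{cor:ranks}). So the conclusion of~\cite{BCDL} breaks down when several products are considered together, even if one records only where their singular number functions vanish. The polynomial $w$ is found by a compactness argument and does not come from a Horn triple. We do not decide which Horn triples with coefficient greater than $1$ have the intersection property.

The closest earlier work is that of Bachner~\cite{Ba}. He showed that, for a group satisfying a strong form of \.Zuk's spectral condition, matrices that almost satisfy the relations in the rank metric can be conjugated to be almost unitary. With the non-hyperlinear groups of~\cite{ALT}, this gave groups that are not linear sofic. That is an obstruction for matrices. It does not pass formally to $R^\omega$, because rank is not continuous in the $2$-norm, but his argument does adapt to finite von Neumann algebras, and Lemmas~\ref{lem:coercive} and~\ref{lem:critical} carry out this adaptation. Our new analytic result is Theorem~\ref{thm:unitary}, in which a representation by unbounded operators is conjugated to an exactly unitary one.

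The other ingredient starts from the theorem of Chifan, Drimbe and Ioana~\cite{CDI} that every finite von Neumann algebra with separable predual lies in a factor generated by a representation of a given non-elementary hyperbolic group. We refine their construction so that the linear relations among the unitaries determine the trace. Rigidity of isomorphisms between entire projection lattices, or entire rings of affiliated operators, was proved by Mori~\cite{Mo} and by Ayupov and Kudaybergenov~\cite{AK}.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:ineq} contains two inequalities for products of invertible operators, and Section~\ref{sec:similar} uses them to prove similarity to unitary representations. Section~\ref{sec:groups} constructs groups of unitaries that determine the trace. Section~\ref{sec:rings} proves the theorem on subrings, and Section~\ref{sec:flags} the theorem on flags and its consequences.

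\section{Preliminaries in finite von Neumann algebras}
\label{sec:prelim}

Every finite von Neumann algebra below comes with a normal, faithful, tracial state $\tau$, and an {\em embedding} is a unital, trace preserving $*$-homomorphism. We write $U(\Ncal)$ for the unitary group, $GL(\Ncal)$ for the group of invertible elements of $\Ncal$, and $\|x\|_2=\tau(x^*x)^{1/2}$. An algebra is {\em embeddable} if all of its von Neumann subalgebras with separable predual embed in $R^\omega$. Ultraproducts of embeddable algebras are embeddable.

\subsection{Affiliated operators and rank}

Let $\Aff(\Ncal)$ be the $*$-algebra of closed, densely defined operators affiliated with $\Ncal$. The {\em rank} $\rk(x)$ is the trace of the range projection of $x$. It satisfies
\[
\rk(x^*)=\rk(x),\quad \rk(x+y)\le\rk(x)+\rk(y),\quad \rk(xy)\le\min(\rk(x),\rk(y)).
\]
The word {\em invertible} will mean invertible in $\Aff(\Ncal)$, which is the same as having rank $1$. Every $x$ becomes invertible after adding a partial isometry of rank $1-\rk(x)$.

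Let $s_x$ be the singular number function of $x$; see~\cite{FK}. A sequence $x_k\in\Aff(\Ncal_k)$ tends to $0$ {\em in measure} if $s_{x_k}(t)\to0$ for every $t>0$. This holds, for instance, if $\rk(x_k)\to0$. For a norm bounded sequence it is equivalent to $\|x_k\|_2\to0$. We have
\begin{equation}\label{eq:weyl}
s_{x+y}(t+t')\le s_x(t)+s_y(t'),\qquad s_{xy}(t+t')\le s_x(t)s_y(t'),
\end{equation}
and $\Aff(\Ncal)$ is a complete topological $*$-algebra for convergence in measure.

\subsection{Projections and lattice polynomials}

For $x\in\Aff(\Ncal)$ and a projection $P\in\Ncal$, let $x\cdot P$ be the range projection of $xP$. If $x$ is invertible, then $P\mapsto x\cdot P$ is a trace preserving lattice automorphism. A {\em lattice polynomial} is an expression formed from variables by $\wedge$ and $\vee$; complements are not allowed. Every lattice polynomial is Lipschitz, with a constant independent of $\Ncal$, for the metric
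\[
d(P,Q)=\tau(P\vee Q)-\tau(P\wedge Q).
\]
Also $d(x\cdot P,y\cdot P)\le2\rk(x-y)$.

On $M_n(\Ncal)$ we use $\Tr=n\tau$, and we write $e_1,\ldots,e_n$ for the diagonal matrix units. The map $P\mapsto P\Aff(\Ncal)^n$ identifies the projections of $M_n(\Ncal)$ with the finitely generated submodules of the right module $\Aff(\Ncal)^n$. Under this identification $\wedge$ is intersection and $\vee$ is sum (see~\cite[Chapter~8]{Lu}). We write $\xi^{(j)}$ for the vector having $\xi$ in position $j$ and zeros elsewhere, and for $i\ne j$ we put
\begin{equation}\label{eq:graph}
G_{ij}(y)=\{\xi^{(i)}+(y\xi)^{(j)}\mid\xi\in\Aff(\Ncal)\}.
\end{equation}
This projection lies below $e_i+e_j$ and has $\Tr G_{ij}(y)=1$. Its $(i,i)$ entry is $(1+y^*y)^{-1}$ and its $(j,i)$ entry is $y(1+y^*y)^{-1}$.

\subsection{Characters}
\label{subsec:char}

A {\em character} of a group $\Lambda$ is a positive definite class function $\chi$ with $\chi(1)=1$. There are then a finite von Neumann algebra $\Mcal$ and a homomorphism $\pi:\Lambda\to U(\Mcal)$ whose range generates $\Mcal$, such that $\chi=\tau\circ\pi$. The pair $(\Mcal,\pi)$ is unique up to isomorphism. In particular, if a group $A\subseteq U(\Mcal)$ generates $\Mcal$, then every trace preserving homomorphism $A\to U(\Ncal)$ extends to an embedding of $\Mcal$.

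\section{Inequalities for products of invertible operators}
\label{sec:ineq}

For invertible $x\in\Aff(\Ncal)$, put
\[
\psi(x)=1-2(1+x^*x)^{-1}=\tanh\log|x|,\qquad \ell(x)=\|\psi(x)\|_2.
\]
The self-adjoint contraction $\psi(x)$ is the unitarity defect of~\cite{Ba}; it vanishes exactly when $x$ is unitary. If $x=u|x|$ is the polar decomposition, then
\begin{equation}\label{eq:inverse}
\psi(x^{-1})=-\psi(x^*)=-u\psi(x)u^*,\qquad \ell(x^{-1})=\ell(x).
\end{equation}
By the resolvent identity, $\psi(x)-\psi(y)$ has the same rank as $x^*x-y^*y$. Therefore
\begin{equation}\label{eq:rankpsi}
\rk(\psi(x)-\psi(y))\le2\rk(x-y),\qquad \|\psi(x)-\psi(y)\|\le2.
\end{equation}
In the two proofs of this section, $2$-norms of matrices over $\Ncal$ are taken with respect to $\Tr$.

\begin{lemma}\label{lem:perturb}
Let $x,y\in\Aff(\Ncal)$ be invertible and let $x=u|x|$. Then
\[
\|\psi(xy)-\psi(y)\|_2\le6\ell(x),\qquad \|\psi(yx)-u^*\psi(y)u\|_2\le6\ell(x).
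\]
\end{lemma}
\begin{proof}
Since $\psi(xy)=\psi(|x|y)$ and $\psi(yu)=u^*\psi(y)u$, we may assume $x\ge0$. In $M_2(\Ncal)$, let $G=G_{12}(y)$. Then
\[
G_{12}(xy)=\diag(1,x)\cdot G,\qquad G_{12}(yx)=\diag(x^{-1},1)\cdot G.
\]
Let $g$ be either of these diagonal matrices and put $z=(g-1)(g+1)^{-1}$. Then $\|z\|_2\le\ell(x)$, the operators $1\pm z$ are invertible, and $g=(1+z)(1-z)^{-1}$. Put $Q=(1-z)^{-1}\cdot G$ and $Q_\pm=(1\pm z)\cdot Q$, so that $Q_-=G$ and $Q_+=g\cdot G$. From $(1-Q_\pm)(1\pm z)Q=0$ and $\Tr Q_\pm=\Tr Q$ we get
\[
\|Q_\pm-Q\|_2^2=2\|(1-Q_\pm)Q\|_2^2\le2\|z\|_2^2.
\]
Thus $\|g\cdot G-G\|_2\le2\sqrt2\,\ell(x)$. The $(1,1)$ entry of $G$ is $\frac12(1-\psi(y))$, and $4\sqrt2<6$, so both inequalities follow.
\end{proof}

For matrices, the next inequality is due to Bachner~\cite[Proposition~5.3]{Ba}, with the better constant $1/3$. We give a different proof, which applies directly to unbounded operators.

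\begin{prop}\label{prop:triangle}
If $x_1,x_2,x_3\in\Aff(\Ncal)$ and $x_1x_2x_3=1$, then, with indices taken modulo $3$,
\begin{equation}\label{eq:triangle}
\sum_{i=1}^3\tau\big(\psi(x_i)\psi(x_{i+1}^{-1})\big)\ge\frac14\sum_{i=1}^3\ell(x_i)^2.
\end{equation}
\end{prop}
\begin{proof}
Put $x_{ii}=1$, $x_{i,i+1}=x_i$ and $x_{i+1,i}=x_i^{-1}$. Then $x_{ij}x_{jk}=x_{ik}$ for all indices. From now on $i,j,k$ are distinct, and $\psi_{ij}=\psi(x_{ij})$. The left side of~\eqref{eq:triangle} is
\[
\Sigma=\sum_{j=1}^3\tau(\psi_{ij}\psi_{kj}).
\]
In $M_3(\Ncal)$ consider the three projections $Q_{ij}=G_{ji}(-x_{ij})=Q_{ji}$. They lie below the projection $K$ onto the kernel of the row $(x_{11},x_{12},x_{13})$, and $\Tr K=2$. The $(j,j)$ entry of $Q_{ij}$ is $\frac12(1-\psi_{ij})$, and $Q_{kj}Q_{ij}=Q_{kj}e_jQ_{ij}$. Hence
\[
\Tr(Q_{kj}Q_{ij})=\tfrac14\tau\big((1-\psi_{kj})(1-\psi_{ij})\big).
\]
Since $\tau(\psi_{ij})+\tau(\psi_{ji})=0$, these three numbers have sum $(3+\Sigma)/4$. Let $Q=Q_{12}+Q_{23}+Q_{31}$ and $D=Q-\frac32K$. Then
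\[
\Tr D^2=\Big(3+\frac{3+\Sigma}2\Big)-9+\frac92=\frac\Sigma2.
\]
Using $e_jQ_{ik}=0$ and $KQ_{ij}=Q_{ij}$, we also find
\[
e_jDQ_{ij}=e_j\big(Q_{kj}-\tfrac12\big)Q_{ij}=-\tfrac12\psi_{kj}\,e_jQ_{ij}.
\]
Now $Q\le2$, because $Q_{ij}\le e_i+e_j$. Summing over the six ordered pairs $(i,j)$, we obtain
\begin{equation}\label{eq:onesided}
\Sigma\ge\Tr(DQD)\ge\sum_{(i,j)}\|e_jDQ_{ij}\|_2^2=\frac18\sum_{(i,j)}\tau\big(\psi_{kj}^2(1-\psi_{ij})\big).
\end{equation}
Replacing each $x_i$ by $(x_i^*)^{-1}$ preserves the hypothesis, changes the sign of every $\psi_{ij}$, and leaves $\Sigma$ unchanged. The average of~\eqref{eq:onesided} for the two triples is $\Sigma\ge\frac18\sum_{(k,j)}\|\psi_{kj}\|_2^2$, which is~\eqref{eq:triangle}.
\end{proof}

\section{Similarity to unitary representations}
\label{sec:similar}

Let $S$ consist of finitely many letters and their formal inverses. Let $T$ be a finite set of cyclically reduced words $s_1s_2s_3$ in $S$, such that every letter or its inverse occurs in one of them, and let $\Gamma$ be the group with these relators. The {\em link} is the multigraph with vertex set $S$ having the edges
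\[
\{s_1,s_2^{-1}\},\quad\{s_2,s_3^{-1}\},\quad\{s_3,s_1^{-1}\}
\]
for each relator. Its stationary measure $\mu(s)=\deg(s)/(6|T|)$ satisfies $\mu(s)=\mu(s^{-1})>0$. Throughout this section we assume:
\begin{equation}\label{eq:gap}
\begin{gathered}
\text{the second largest eigenvalue of the random walk on the link}\\
\text{is at most $\kappa$, where $0\le\kappa<1/4$.}
\end{gathered}
\end{equation}
Eigenvalues are counted with multiplicity. We put $C_0=(\frac14-\kappa)^{-1/2}$.

A tuple $x=(x_s)_{s\in S}$ of invertible elements of $\Aff(\Ncal)$ is {\em symmetric} if $x_{s^{-1}}=x_s^{-1}$ for all $s$. For such a tuple, let
\[
m(x)=\sum_{s\in S}\mu(s)\psi(x_s),\qquad L(x)=\Big(\sum_{s\in S}\mu(s)\ell(x_s)^2\Big)^{1/2},
\]
and write $gxg^{-1}$ for $(gx_sg^{-1})_{s\in S}$. The next lemma, and the case $\delta=0$ of the one after it, follow Sections~4 and~5 of~\cite{Ba}.

\begin{lemma}\label{lem:coercive}
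Let $x$ be symmetric, and suppose $\rk(x_{s_1}x_{s_2}x_{s_3}-1)\le\eps$ for all relators. Then
\[
L(x)^2\le C_0^2\big(\|m(x)\|_2^2+4\eps\big).
\]
\end{lemma}
\begin{proof}
Fix a relator. Replacing $x_{s_3}$ by $(x_{s_1}x_{s_2})^{-1}$ changes this operator and its inverse by rank at most $\eps$. By~\eqref{eq:rankpsi}, it changes $\psi(x_{s_3}^{\pm1})$ by at most $4\eps$ in the $1$-norm. So~\eqref{eq:triangle} holds for $x_{s_1},x_{s_2},x_{s_3}$ with an error of at most $10\eps$. Summing over the relators and dividing by the number $3|T|$ of edges gives
\[
\frac14L(x)^2-4\eps\le\frac1{3|T|}\sum_{\text{edges }\{s,t\}}\tau\big(\psi(x_s)\psi(x_t)\big).
\]
The right side is the quadratic form of the random walk, evaluated at the Hilbert space valued function $s\mapsto\psi(x_s)$. This function has mean $m(x)$, so by~\eqref{eq:gap} the right side is at most $\|m(x)\|_2^2+\kappa L(x)^2$.
\end{proof}

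\begin{lemma}\label{lem:critical}
For every symmetric tuple $x$ and every $\delta\ge0$,
\[
\inf_{g\in GL(\Ncal)}\|m(gxg^{-1})+\delta\psi(g^{-1})\|_2=0.
\]
\end{lemma}
\begin{proof}
Given $\eps>0$, spectral truncation gives a symmetric tuple $x'$ in $GL(\Ncal)$ with $\rk(x_s-x_s')\le\eps$ for all $s$. By~\eqref{eq:rankpsi}, $m(gxg^{-1})$ and $m(gx'g^{-1})$ differ by at most $2\sqrt{2\eps}$ in the $2$-norm, whatever $g$ is. So we may assume $x_s\in GL(\Ncal)$.

For $g\in GL(\Ncal)$, put $v(g)=m(gxg^{-1})+\delta\psi(g^{-1})$ and
\[
\Phi(g)=\sum_s\mu(s)\,\tau\log\big(1+|gx_sg^{-1}|^2\big)+2\delta\,\tau\log\big(|g|+|g|^{-1}\big).
\]
Thus $0\le\Phi(g)<\infty$. For $h=h^*\in\Ncal$ and $y\in GL(\Ncal)$, differentiation under the trace gives
\begin{align*}
\frac d{dt}\Big|_{t=0}\tau\log\big(1+|e^{th}ye^{-th}|^2\big)&=\tau\big(h(\psi(y^*)-\psi(y))\big),\\
\frac d{dt}\Big|_{t=0}\tau\log\big(|e^{th}g|+|e^{th}g|^{-1}\big)&=\tau\big(h\psi(g^*)\big).
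\end{align*}
By~\eqref{eq:inverse} and the symmetry of $\mu$, it follows that
\[
\frac d{dt}\Phi(e^{th}g)=-2\tau\big(h\,v(e^{th}g)\big).
\]
For $t\ge0$ we have $\ell(e^{\pm th})\le t\|h\|_2$, so Lemma~\ref{lem:perturb} gives
\[
\|v(e^{th}g)-v(g)\|_2\le(12+6\delta)\,t\|h\|_2.
\]
Taking $h=v(g)$ and $t_0=(24+12\delta)^{-1}$, we get $\Phi(e^{t_0h}g)\le\Phi(g)-t_0\|v(g)\|_2^2$. Hence $v(g)\to0$ along any sequence on which $\Phi$ tends to its infimum.
\end{proof}

The term containing $\delta$ is there to keep $g$ close to a unitary.

\begin{lemma}\label{lem:halve}
Let $x$ be a symmetric tuple that satisfies the relations of $\Gamma$ exactly. Then there is a positive $g\in GL(\Ncal)$ such that
\[
L(gxg^{-1})\le\tfrac12L(x),\qquad \ell(g)\le11C_0L(x).
\]
\end{lemma}
\begin{proof}
Put $a=L(x)\le1$. We may assume $a>0$. Let $\delta=a/(4C_0)$. By Lemma~\ref{lem:critical}, there is $g\in GL(\Ncal)$ such that $y=gxg^{-1}$ and $J=\psi(g^{-1})$ satisfy
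\begin{equation}\label{eq:critical}
\|m(y)+\delta J\|_2\le\delta a.
\end{equation}
Put $b=\|J\|_2=\ell(g)\le1$. Lemma~\ref{lem:coercive}, with $\eps=0$, gives
\begin{equation}\label{eq:Ly}
L(y)\le C_0\delta(a+b)\le a/2.
\end{equation}
Write $y_s=u_s|y_s|$. Applying Lemma~\ref{lem:perturb} to the two sides of $x_sg^{-1}=g^{-1}y_s$, we get
\[
\|J-u_s^*Ju_s\|_2\le6\big(\ell(x_s)+\ell(y_s)\big).
\]
By~\eqref{eq:inverse} and the symmetry of $\mu$,
\[
\tau(m(y)J)=\frac12\sum_s\mu(s)\,\tau\big(\psi(y_s)(J-u_s^*Ju_s)\big).
\]
So the Cauchy--Schwarz inequality and~\eqref{eq:Ly} give
\[
|\tau(m(y)J)|\le3L(y)\big(a+L(y)\big)\le5C_0\delta\,a(a+b).
\]
Pairing~\eqref{eq:critical} with $J$ and dividing by $\delta$, we conclude that
\[
b^2\le5C_0a(a+b)+ab.
\]
Either $b\le a$, or this inequality yields $b\le(10C_0+1)a$. In both cases $b\le11C_0a$. Finally, replacing $g$ by $|g|$ changes neither $\ell(g)$ nor $L(gxg^{-1})$.
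\end{proof}

\begin{thm}\label{thm:unitary}
Suppose $\Gamma$ satisfies~\eqref{eq:gap}. Let $\Ncal$ be a finite von Neumann algebra and let $\rho$ be a homomorphism from $\Gamma$ to the group of invertible elements of $\Aff(\Ncal)$. Then there is an invertible $h\in\Aff(\Ncal)$ such that $h\rho(\Gamma)h^{-1}\subseteq U(\Ncal)$.
\end{thm}
\begin{proof}
Let $x_s=\rho(s)$. Repeated use of Lemma~\ref{lem:halve} gives positive $g_k\in GL(\Ncal)$ such that, with $h_k=g_k\cdots g_1$,
\[
L(h_kxh_k^{-1})\le2^{-k},\qquad \ell(g_k)\le22C_02^{-k}.
\]
By Chebyshev's inequality, the spectral projection on which $|\log g_k|>2^{-k/2}$ has trace at most $C2^{-k}$, with $C$ independent of $k$. Replacing $g_k$ by $1$ on this projection gives a positive $g_k'$ with
\[
\|\log g_k'\|\le2^{-k/2},\qquad \rk(g_k-g_k')\le C2^{-k}.
\]
Fix $j$. For $k>j$, the operator $h_k$ differs by rank at most $C2^{-j}$ from $g_k'\cdots g_{j+1}'h_j$, and the same is true of their inverses. The latter products and their inverses converge in norm as $k\to\infty$. Since $j$ is arbitrary, $(h_k)$ and $(h_k^{-1})$ are Cauchy in measure. So $h_k$ converges in measure to an invertible $h$, and $h_kx_sh_k^{-1}\to hx_sh^{-1}$. As $\ell(h_kx_sh_k^{-1})\to0$, we have $|h_kx_sh_k^{-1}|^2\to1$ in measure. Thus $hx_sh^{-1}$ is unitary for every $s\in S$.
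\end{proof}

\section{Groups of unitaries that determine the trace}
\label{sec:groups}

For a group $A\subseteq U(\Mcal)$, let $\Ints[A]$ be the subring of $\Mcal$ that it generates. This is in general a proper quotient of the group ring. A function $\phi:A\to\mathbb C$ is {\em additive} if it extends to an additive map on $\Ints[A]$.

\begin{defi}
A countable group $A\subseteq U(\Mcal)$ is {\em determining} for $\Mcal$ if it generates $\Mcal$ and $\tau$ is its only additive character.
\end{defi}

In that case $\Mcal$ has separable predual. It is also a factor, since a nontrivial central projection would give a second additive character. Every additive, positive definite class function on $A$ is a multiple of $\tau$.

\begin{lemma}\label{lem:countable}
Every finite von Neumann algebra with separable predual embeds in a II$_1$-factor having a determining group $A$ such that $A$ contains a Haar unitary and has a perfect subgroup of index $2$.
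\end{lemma}
\begin{proof}
Embed the algebra in a II$_1$-factor with separable predual (see~\cite[Section~8]{BCDLT10}), and let $\Mcal_0$ be the tensor product of this factor with its complex conjugate. The flip gives a conjugate linear $*$-automorphism $\theta$ of $\Mcal_0$ with $\theta^2=\mathrm{id}$.

Every contraction in $\Mcal_0$ is the mean of two unitaries. So by Dixmier's theorem, for $u\in U(\Mcal_0)$ and $k\ge1$ there are $c\in\mathbb Q(i)$ and unitaries $v_1,\ldots,v_r,w,w'$ such that
\begin{equation}\label{eq:dixmier}
\frac1r\sum_{j=1}^rv_juv_j^{-1}-c=\frac1{2k}(w+w').
\end{equation}
The group $U(\Mcal_0)$ is perfect~\cite{Br}. By adjoining countably many elements at a time, we therefore obtain a countable, perfect, $\theta$-invariant group $A_0\subseteq U(\Mcal_0)$ that generates $\Mcal_0$, contains $i$ and a Haar unitary, and contains unitaries as in~\eqref{eq:dixmier} for every $u\in A_0$ and every $k$.

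In $M_2(\Mcal_0)$, put $\Delta(u)=\diag(u,\theta(u))$ and $v=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, so that $v\Delta(u)v=\Delta(\theta(u))$. The group $A=\Delta(A_0)\cup\Delta(A_0)v$ generates $M_2(\Mcal_0)$. Let $\phi$ be an additive character of $A$. Since $\Delta(i)$ anticommutes with every $\Delta(u)v$, both $\phi(\Delta(i))$ and $\phi(\Delta(u)v)$ are zero. Applying $\phi\circ\Delta$ to~\eqref{eq:dixmier} now gives
\[
|\phi(\Delta(u))-\operatorname{Re}c|\le1/k.
\]
The same holds with $\tau$ in place of $\phi$. As $k$ is arbitrary, $\phi=\tau$.
\end{proof}

For a countable set $\Omega$, let $A^\Omega$ be the group of all functions $\Omega\to A$, and let $A^{(\Omega)}$ be the subgroup of finitely supported ones. We write $a_b$ for the function equal to $a$ at $b$ and to $1$ elsewhere.

\begin{lemma}\label{lem:wreath}
Let $A$ be determining for a II$_1$-factor $\Mcal$, and let $\Lambda$ be a countable group with
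\[
A^{(\Omega)}\subseteq\Lambda\subseteq A^\Omega\rtimes\operatorname{Sym}(\Omega).
\]
Suppose that for each $(f,\sigma)\in\Lambda\setminus A^{(\Omega)}$, either $\sigma$ moves infinitely many points, or $\sigma=1$ and $f$ takes some nonscalar value infinitely often. Then there are a II$_1$-factor $\Mcal_1\supseteq\Mcal$ and a homomorphism $\pi:\Lambda\to U(\Mcal_1)$ such that $\ker\pi\subseteq A^{(\Omega)}$ and $\pi(\Lambda)$ is determining for $\Mcal_1$.
\end{lemma}
\begin{proof}
Put $\chi(f)=\prod_b\tau(f(b))$ for $f\in A^{(\Omega)}$, and $\chi=0$ on the rest of $\Lambda$. The subgroup $A^{(\Omega)}$ is normal, and the restriction of $\chi$ to it is a character invariant under conjugation by $\Lambda$. So $\chi$ is a character of $\Lambda$. Let $(\Mcal_1,\pi)$ be associated to $\chi$ as in \S\ref{subsec:char}. Then $\ker\pi\subseteq A^{(\Omega)}$, and for each $b$ the map $a\mapsto\pi(a_b)$ extends to an embedding of $\Mcal$.

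Let $\phi$ be an additive character of $\pi(\Lambda)$, regarded as a trace on the complex group algebra of $\Lambda$. We must show $\phi=\chi$. Take $y\in A^{(\Omega)}$ with $y(b)=1$, and let $z=1+\lambda y$ with $|\lambda|=1$. The function
\[
a\mapsto\phi(z^*a_bz)=2\phi(a_b)+\lambda\phi(a_by)+\bar\lambda\phi(a_by^{-1})
\]
is an additive, positive definite class function on $A$, hence a multiple of $\tau$. Extracting the coefficient of $\lambda$ gives $\phi(a_by)=\tau(a)\phi(y)$. By induction on the size of the support, $\phi=\chi$ on $A^{(\Omega)}$.

Now let $g=(f,\sigma)\notin A^{(\Omega)}$. If $\sigma\ne1$, choose a nonscalar $a\in A$, and points $b_1,b_2,\ldots$ moved by $\sigma$ such that the sets $\{b_k,\sigma b_k\}$ are pairwise disjoint. If $\sigma=1$, choose distinct points $b_k$ at which $f$ has the same nonscalar value $u$, and choose $a\in A$ not commuting with $u$. In either case the commutators
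\[
c_k=a_{b_k}\,g\,a_{b_k}^{-1}g^{-1}\in A^{(\Omega)}
\]
are supported in the disjoint sets $\{b_k,\sigma b_k\}$. The number $t=\operatorname{Re}\chi(c_k)$ equals $|\tau(a)|^2$ in the first case and $\operatorname{Re}\tau(aua^{-1}u^{-1})$ in the second. So it is independent of $k$, and $t<1$.

For a finite set $F$ of indices, conjugation by $\prod_{k\in F}a_{b_k}$ takes $g$ to $(\prod_{k\in F}c_k)g$. Hence $\phi(g)=\phi(z_rg)$, where $z_r=\prod_{k=1}^r\frac12(1+c_k)$. By the Cauchy--Schwarz inequality,
\[
|\phi(g)|^2\le\phi(z_rz_r^*)=\chi(z_rz_r^*)=\Big(\frac{1+t}2\Big)^r.
\]
Letting $r\to\infty$ gives $\phi(g)=0$.
\end{proof}

The next proof uses the wreath product method of B.~H.\ Neumann and H.\ Neumann~\cite{NN}.

\begin{lemma}\label{lem:fg}
Every finite von Neumann algebra with separable predual embeds in a II$_1$-factor having a finitely generated determining group that maps onto $\Ints$.
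\end{lemma}
\begin{proof}
Take $A$ from Lemma~\ref{lem:countable}, and let $v\in A$ lie outside the perfect subgroup of index $2$. Let $u_1,u_2,\ldots$ list every element of $A$ infinitely often. Define $f\in A^\Ints$ by $f(2^k)=u_k$ for $k\ge1$, and $f=1$ elsewhere. Let $\Lambda\subseteq A^\Ints\rtimes\Ints$ be generated by $f$, by the shift, and by the copy $v_0$ of $v$ at the point $0$.

Put $f_j(b)=f(b+j)$. A nonzero integer is a difference of two powers of $2$ in at most one way. So for $j\ne j'$ the supports of $f_j$ and $f_{j'}$ have at most one point in common. In particular, for $k\ne l$ the commutator of $f_{2^k}$ and $f_{2^l}$ is $[u_k,u_l]_0$. Since $A$ is generated by $v$ and commutators, $\Lambda$ contains $A^{(\Ints)}$.

The $f_j$ commute modulo $A^{(\Ints)}$. Thus an element of $\Lambda\cap A^\Ints$ agrees, off a finite set, with a finite product $\prod_jf_j^{n_j}$. If it is not finitely supported, then some $n_j$ is nonzero, and its value at $2^k-j$ is $u_k^{n_j}$ for all large $k$. As a fixed Haar unitary occurs infinitely often among the $u_k$, some nonscalar value is taken infinitely often. So Lemma~\ref{lem:wreath} applies. The group $\pi(\Lambda)$ maps onto $\Ints$ because $\ker\pi\subseteq A^{(\Ints)}$.
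\end{proof}

We now fix, for the rest of the paper, a non-elementary hyperbolic group $\Gamma$ with a presentation satisfying~\eqref{eq:gap}. Such groups exist. Indeed, consider random triangular presentations at a fixed density between $1/3$ and $1/2$, and let the number of generators tend to infinity. With probability tending to $1$ the group is infinite and hyperbolic~\cite{Zu}, and the second eigenvalue of the link tends to $0$ in probability (see~\cite{Zu,KK} and~\cite[Section~7]{LS}). By \.Zuk's criterion~\cite{Zu}, such a group has property~(T), so it is not virtually cyclic.

We need the following theorem of Chifan, Ioana, Osin and Sun~\cite{CIOS}. This formulation combines Theorem~2.2(2) of~\cite{CDI} with the last corollary of Section~2 of that paper.

\begin{thm}\label{thm:cios}
Let $H$ be a non-elementary hyperbolic group and let $A$ be a finitely generated group. Then there are a group $B$ and a quotient $\Lambda$ of $H$ such that $\Lambda\subseteq A^B\rtimes B$, with $B$ acting on itself by translation, and such that the projection $\Lambda\to B$ is onto and has kernel $A^{(B)}$.
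\end{thm}

\begin{prop}\label{prop:determining}
Every finite von Neumann algebra with separable predual embeds in a II$_1$-factor $\Mt$ for which there is a homomorphism $\pi:\Gamma\to U(\Mt)$ whose range is determining.
\end{prop}
\begin{proof}
Take $A$ from Lemma~\ref{lem:fg}, and then take $\Lambda$ and $B$ from Theorem~\ref{thm:cios} with $H=\Gamma$. If $B$ were finite, a finite index subgroup of $\Gamma$ would map onto $A^{(B)}$ and hence onto $\Ints$, contrary to property~(T). So every nontrivial element of $B$ moves infinitely many points, and Lemma~\ref{lem:wreath} applies with $\Omega=B$.
\end{proof}

\section{Homomorphisms of finitely generated subrings}
\label{sec:rings}

Let $\Mcal$ be any finite von Neumann algebra with separable predual, and let $\Mt\supseteq\Mcal$ and $\pi$ be as in Proposition~\ref{prop:determining}. The ring $\mathcal R=\Ints[\pi(\Gamma)]$ is generated by the finitely many unitaries $\pi(s)$, $s\in S$, and its linear span is weakly dense in $\Mt$; this is the sense in which we call it weakly dense. Let
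\[
\mathcal I=\big\{p\in\Ints\langle X_s\mid s\in S\rangle\ \big|\ p\big((\pi(s))_{s\in S}\big)=0\big\}
\]
be its ideal of relations. These are polynomials in noncommuting variables, without adjoints.

\begin{thm}\label{thm:ring}
The II$_1$-factor $\Mt\supseteq\Mcal$ and its subring $\mathcal R$ have the following properties.
\begin{enumerate}[(i)]
\item Let $\Ncal$ be a finite von Neumann algebra and let $\rho:\mathcal R\to\Aff(\Ncal)$ be a unital ring homomorphism. Then there are an embedding $\alpha:\Mt\to\Ncal$ and an invertible $h\in\Aff(\Ncal)$ such that
\[
\rho(r)=h^{-1}\alpha(r)h\qquad(r\in\mathcal R).
\]
\item Let $\Ncal_k$ be finite von Neumann algebras, and suppose that tuples $x^{k}\in\Aff(\Ncal_k)^S$ satisfy $\rk p(x^{k})\to0$ for every $p\in\mathcal I$. Then $\Mt$ embeds in the ultraproduct $\prod_\omega\Ncal_k$, for every free ultrafilter $\omega$ on $\mathbb N$.
\end{enumerate}
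\end{thm}
\begin{proof}
For (i), apply Theorem~\ref{thm:unitary} to $\rho\circ\pi$. We get an invertible $h$ such that the ring homomorphism $\alpha=h\rho(\cdot)h^{-1}$ maps $\pi(\Gamma)$ into $U(\Ncal)$. Then $\tau\circ\alpha$ is an additive character of $\pi(\Gamma)$, so it equals the trace of $\Mt$. By \S\ref{subsec:char}, $\alpha$ extends to an embedding of $\Mt$.

For (ii), observe that the hypothesis is unaffected by conjugating the tuples, or by changing their entries by operators whose ranks tend to $0$. Since $X_sX_{s^{-1}}-1\in\mathcal I$, we may therefore assume that each $x^{k}$ is symmetric. The ideal $\mathcal I$ also contains $X_{s_1}X_{s_2}X_{s_3}-1$ for every relator. So by Lemma~\ref{lem:coercive} and Lemma~\ref{lem:critical} with $\delta=0$, we may assume that $L(x^{k})\to0$.

Let $u^{k}_s$ be the unitary in the polar decomposition of $x^{k}_s$. Then $x^{k}_s-u^{k}_s\to0$ in measure. By~\eqref{eq:weyl}, $p(x^{k})-p(u^{k})\to0$ in measure for every polynomial $p$. If $p\in\mathcal I$, the norm bounded sequence $p(u^{k})$ thus tends to $0$ in measure, and so in the $2$-norm. The sequences $(u^{k}_s)_k$ therefore define a unital ring homomorphism $\mathcal R\to\prod_\omega\Ncal_k$, to which we apply~(i).
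\end{proof}

\begin{cor}\label{cor:rings}
\begin{enumerate}[(i)]
\item For every II$_1$-factor $\Ncal$ with separable predual, some finitely generated unital subring of a II$_1$-factor has no unital homomorphism into $\Aff(\Ncal)$.
\item There are finitely many noncommutative polynomials $p_j$ with integer coefficients and without adjoints, and a number $c>0$, such that the $p_j$ have a common zero in a II$_1$-factor, while $\sum_j\rk p_j(x)\ge c$ for every tuple $x$ of operators affiliated with an embeddable algebra.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), use Theorem~\ref{thm:ring}(i) with an $\Mcal$ that does not embed in $\Ncal$; one exists by Ozawa's theorem~\cite{Oz}. For (ii), take $\Mcal$ non-embeddable~\cite{JNVWY} and enumerate $\mathcal I$ as $p_1,p_2,\ldots$. Suppose that for every $k$ there were a tuple $x^{k}$, affiliated with an embeddable algebra, with $\sum_{j\le k}\rk p_j(x^{k})<1/k$. Then $\Mt$ would be embeddable by Theorem~\ref{thm:ring}(ii), a contradiction.
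\end{proof}

\section{Intersections of flags and ranks of products}
\label{sec:flags}

Put $n=|S|+3$ and identify $S$ with $\{4,\ldots,n\}$. The integer $n$ does not depend on $\Mcal$. A {\em configuration} in a II$_1$-factor is a triple $\Ccal=(E,F,P)$ consisting of two flags
\[
E_1\le\cdots\le E_n=1,\qquad F_1\le\cdots\le F_n=1,\qquad \tau(E_j)=\tau(F_j)=j/n,
\]
and a projection $P$ of trace $2/n$. Invertible operators and embeddings act on configurations entry by entry. The distance between two configurations is the sum of the distances between their entries. All lattice polynomials in this section have the entries of a configuration as their variables. We will use the polynomials
\[
K_j=E_j\wedge F_{n+1-j},\qquad K^j=\bigvee_{l\ne j}K_l,\qquad K^{ij}=\bigvee_{l\ne i,j}K_l
\]
and
\[
w_0=\bigvee_{j<n}(E_j\wedge F_{n-j})\ \vee\bigvee_{i\le2,\ j\ne i}(P\wedge K^{ij}).
\]

Every II$_1$-factor $\Ncal$ can be written as $M_n(\Ncal_0)$. For a tuple $x=(x_4,\ldots,x_n)$ of invertible elements of $\Aff(\Ncal_0)$, let $\Ccal(x)$ be the configuration given by $E_j=e_1+\cdots+e_j$, $F_j=e_{n-j+1}+\cdots+e_n$ and
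\[
P=\{(\xi,\ \eta,\ \xi+\eta,\ x_4\xi+\eta,\ \ldots,\ x_n\xi+\eta)\mid\xi,\eta\in\Aff(\Ncal_0)\}.
\]
For this configuration, $K_j=e_j$ and $w_0=0$. The next two lemmas are a form of the coordinatization method of von Staudt and von Neumann~\cite{vN}.

\begin{lemma}\label{lem:standard}
There is a constant $C$, depending only on $n$, with the following property. For every configuration $\Ccal$ in a II$_1$-factor $\Ncal=M_n(\Ncal_0)$ there are an invertible $g\in\Aff(\Ncal)$ and a tuple $x$ such that
\[
d\big(\Ccal,\,g\cdot\Ccal(x)\big)\le C\,\tau(w_0(\Ccal)).
\]
\end{lemma}
\begin{proof}
Let $\eps=\tau(w_0(\Ccal))$. We may act on $\Ccal$ by invertible operators, and we may move it a bounded number of times by a distance $O(\eps)$. After such changes $\tau(w_0)$ is still $O(\eps)$.

Since $\tau(K_j)\ge1/n$, there is a partial isometry $h_j$ from $e_j$ onto a projection $K_j'\le K_j$. For $j>1$,
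\[
(K_1'\vee\cdots\vee K_{j-1}')\wedge K_j'\le E_{j-1}\wedge F_{n+1-j}\le w_0(\Ccal).
\]
So $h=\sum_jh_j$ has rank at least $1-n\eps$. Moreover,
\[
h\cdot(e_1+\cdots+e_j)\le E_j,\qquad h\cdot(e_{n-j+1}+\cdots+e_n)\le F_j,
\]
and in each case the traces differ by at most $n\eps$. Make $h$ invertible by a change of rank at most $n\eps$, and act by its inverse. In this way we may assume that $E$ and $F$ are the flags of the configurations $\Ccal(x)$.

Now $P$ is the range of an $n\times2$ matrix over $\Aff(\Ncal_0)$ with zero kernel. This matrix maps the kernel of its top $2\times2$ block onto $P\wedge K^{12}$. So a change of rank $O(\eps)$ makes that block invertible. After multiplying on the right by its inverse, the rows are
\[
(1,0),\ (0,1),\ (a_3,b_3),\ \ldots,\ (a_n,b_n).
\]
The kernels of $a_j$ and $b_j$ correspond in the same way to $P\wedge K^{2j}$ and $P\wedge K^{1j}$. So a further change of rank $O(\eps)$ makes all $a_j$ and $b_j$ invertible. The operator
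\[
\diag(a_3,\ b_3,\ 1,\ b_3b_4^{-1},\ \ldots,\ b_3b_n^{-1})
\]
fixes the flags and carries the configuration to $\Ccal(x)$, where $x_j=b_3b_j^{-1}a_ja_3^{-1}$.
\end{proof}

\begin{lemma}\label{lem:staudt}
For each $p\in\Ints\langle X_4,\ldots,X_n\rangle$ there is a lattice polynomial $w_p$ such that
\[
\tau\big(w_p(\Ccal(x))\big)=\tfrac1n\rk p(x)
\]
for all $\Ncal_0$ and all $x$.
\end{lemma}
\begin{proof}
In the configuration $\Ccal(x)$, the image of a submodule $V$ under the projection onto the coordinates $i$ and $j$ is
\[
[V]_{ij}=(V\vee K^{ij})\wedge(K_i\vee K_j).
\]
Put $x_3=1$. In the notation~\eqref{eq:graph}, for $j\ge3$ we have
\begin{equation}\label{eq:start}
\begin{gathered}
{}[P\wedge K^j]_{12}=G_{12}(-x_j),\qquad [P\wedge K^1]_{2j}=G_{2j}(1),\\
[P\wedge K^2]_{13}=G_{13}(1)=G_{31}(1).
\end{gathered}
\end{equation}
For distinct $i,j,k$, direct calculation gives
\[
\big(G_{ij}(y)\vee G_{jk}(z)\big)\wedge(K_i\vee K_k)=G_{ik}(-zy).
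\]
With $G_{23}(1)$ and $G_{31}(1)$, this formula produces $G_{13}(-y)$ from $G_{12}(y)$, and $G_{32}(-z)$ from $G_{12}(z)$. From these two it produces $G_{12}(-zy)$. We also have
\[
\big[\big(G_{12}(y)\vee G_{32}(-z)\big)\wedge\big(G_{13}(1)\vee K_2\big)\big]_{12}=G_{12}(y-z).
\]
Consider the set of those $p$ for which $G_{12}(p(x))$ is given by a lattice polynomial independent of $x$. It contains $-1$ and each $-X_j$, and with $p$ and $q$ it contains $p-q$ and $-qp$. So it contains all polynomials. Finally, $(G_{12}(y)\vee K_1)\wedge K_2$ is the range of $y$, placed in the second coordinate.
\end{proof}

\begin{thm}\label{thm:flags}
Every finite von Neumann algebra $\Mcal$ with separable predual embeds in a II$_1$-factor $\Mh$ that is generated by a configuration $\Ccal$ with the following properties. Let $W$ be the set of lattice polynomials that vanish at $\Ccal$.
\begin{enumerate}[(i)]
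\item Let $\Ccal'$ be a configuration in a II$_1$-factor $\Ncal$. Then $w(\Ccal')=0$ for all $w\in W$ if and only if
\[
\Ccal'=g\cdot\beta(\Ccal)
\]
for some embedding $\beta:\Mh\to\Ncal$ and some invertible $g\in\Aff(\Ncal)$.
\item Let $\mathfrak N$ be a class of II$_1$-factors such that $\Mh$ embeds in no ultraproduct of a sequence of members of $\mathfrak N$. Then there are $w\in W$ and $c>0$ such that $\tau(w(\Ccal'))\ge c$ for every configuration $\Ccal'$ in every member of $\mathfrak N$.
\end{enumerate}
\end{thm}
\begin{proof}
With the notation of Section~\ref{sec:rings}, let $\Mh=M_n(\Mt)$ and $\Ccal=\Ccal\big((\pi(s))_{s\in S}\big)$. The von Neumann algebra generated by $\Ccal$ contains the $e_j$ and the projections in~\eqref{eq:start}. The off-diagonal entries of these projections give all matrix units and all $\pi(s)$, so $\Ccal$ generates $\Mh$. The set $W$ contains $w_0$, and it contains $w_p$ for every $p\in\mathcal I$.

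In (i), the condition $\Ccal'=g\cdot\beta(\Ccal)$ is clearly sufficient. Conversely, suppose that all $w\in W$ vanish at $\Ccal'$, and write $\Ncal=M_n(\Ncal_0)$. By Lemma~\ref{lem:standard}, $\Ccal'=g'\cdot\Ccal(x)$ for some $g'$ and $x$. By Lemma~\ref{lem:staudt}, $p(x)=0$ for all $p\in\mathcal I$. So Theorem~\ref{thm:ring}(i) gives an embedding $\alpha:\Mt\to\Ncal_0$ and an invertible $h$ with $x_s=h^{-1}\alpha(\pi(s))h$. We take $\beta$ to be $\alpha$ applied entrywise, and $g=g'\diag(h^{-1},\ldots,h^{-1})$.

Suppose that the conclusion of (ii) fails. The set $W$ is countable and closed under $\vee$. Hence there are configurations $\Ccal_k$ in factors $M_n(\Ncal_k)\in\mathfrak N$ such that $\tau(w(\Ccal_k))\to0$ for every $w\in W$. Lemma~\ref{lem:standard} gives $g_k$ and $x^{k}$ with $d(\Ccal_k,g_k\cdot\Ccal(x^{k}))\to0$. Since lattice polynomials are Lipschitz, Lemma~\ref{lem:staudt} gives $\rk p(x^{k})\to0$ for all $p\in\mathcal I$. By Theorem~\ref{thm:ring}(ii), $\Mh$ embeds in $\prod_\omega M_n(\Ncal_k)$, a contradiction.
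\end{proof}

In particular, $\Mh$ is embeddable if and only if every $w\in W$ vanishes at some configuration in $R^\omega$. Taking $\Mcal$ non-embeddable~\cite{JNVWY}, and $\mathfrak N$ to be the class of embeddable II$_1$-factors, gives the intersection property described in the introduction.

\begin{cor}\label{cor:intersection}
There are a lattice polynomial $w$ and a number $c>0$ such that $\tau(w(\Ccal'))\ge c$ for every configuration $\Ccal'$ in every embeddable II$_1$-factor, while $w(\Ccal)=0$ for some configuration $\Ccal$ in some II$_1$-factor.
\end{cor}

We finish by returning to products of non-invertible operators.

\begin{cor}\label{cor:ranks}
There are an integer $r$ and real numbers $c_{ij}$ such that the inequality
\[
\sum_{i,j=0}^rc_{ij}\rk(A_iA_j)\ge0,\qquad\text{where }A_0=1,
\]
holds for all $A_1,\ldots,A_r\in R^\omega$, and fails for some projections $A_1,\ldots,A_r$ in a II$_1$-factor.
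\end{cor}
\begin{proof}
Take $w$, $c$ and $\Ccal$ from Corollary~\ref{cor:intersection}. Let $V$ consist of all the variables and all the subexpressions of $w$, and put $P_v=v(\Ccal)$ for $v\in V$. Let $A_1,\ldots,A_r$ list the projections $P_v$ and $1-P_v$. The matrices of ranks of products that arise from tuples in $R^\omega$ form a convex set, since every nonzero corner of $R^\omega$ is isomorphic to $R^\omega$. So it suffices to show that the matrix $(\rk(A_iA_j))_{i,j}$ is not in the closure of this set.

Suppose that operators $B_v,B_v'\in R^\omega$, in place of $P_v$ and $1-P_v$, reproduce all its entries to within $\eps$. Let $Q_v$ be the range projection of $B_v$, and let $Q_v'$ be the kernel projection of $B_v'$. Both have trace $\tau(P_v)+O(\eps)$. From
\[
\rk(B_v'B_u)=\tau(Q_u)-\tau(Q_u\wedge Q_v')
\]
we get $\tau(Q_u\wedge Q_v')=\tau(P_u\wedge P_v)+O(\eps)$. The case $u=v$ shows that $d(Q_v,Q_v')=O(\eps)$. Therefore
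\[
\tau(Q_u\wedge Q_v)=\tau(P_u\wedge P_v)+O(\eps),\qquad \tau(Q_u\vee Q_v)=\tau(P_u\vee P_v)+O(\eps).
\]
If $v=u_1\wedge u_2$, then $Q_v$ is within $O(\eps)$ of a subprojection of $Q_{u_1}$ and of a subprojection of $Q_{u_2}$, and its trace is within $O(\eps)$ of that of $Q_{u_1}\wedge Q_{u_2}$. Thus $d(Q_v,Q_{u_1}\wedge Q_{u_2})=O(\eps)$. Joins are treated dually.

The projections $Q_v$ attached to the variables are within $O(\eps)$ of a configuration $\Ccal'$ in $R^\omega$: replace the members of each approximate flag by their successive joins, and then adjust the traces. By induction on the length of $v$, we have $d(Q_v,v(\Ccal'))=O(\eps)$ for all $v\in V$. Since $P_w=0$, this gives
\[
c\le\tau(w(\Ccal'))=O(\eps),
\]
with a constant depending only on $w$ and $n$. So $\eps$ is bounded away from zero, as required.
\end{proof}

\end{document}
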